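\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem*{unremarks}{Remarks}
\def\Z{\mathbb{Z}}
\def\ee{\varepsilon}
\def\E{{\mathbf E}}
\def\P{{\mathbf P}}
\def\one{{\mathbf 1}}
\def\G{{\mathcal G}}
\def\T{{\mathcal T}}
\def\LL{{\mathcal L}}
\def\ZZ{{\mathcal Z}}
\def\kk{{\mathsf k}}
\def\cc{{\mathsf c}}
\def\vv{{\mathbf v}}
\def\Cap{\operatorname{cap}}
\def\conn{\leftrightarrow}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1}}

\begin{document}

\begin{center}
{\large\bf Smoothness of the Percolation Survival Function at the Critical Point}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
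\end{center}

\begin{abstract}
Let $g(p)$ be the probability that the root of a transitive graph lies in an infinite cluster of Bernoulli bond percolation. We determine regularity properties of $g$ at the left endpoint of $[p_c,1)$. On a nonamenable graph, every derivative of $g$ extends continuously to $p_c$. Our hypothesis here is Hutchcroft's $L^2$ boundedness condition, which a recent preprint establishes for all such graphs. On $\Z^d$ with $d\ge 11$, the first $k$ derivatives extend continuously whenever $d>2k+4$. In particular, $g$ has a Taylor expansion at criticality with error $(p-p_c)^{(d-4)/2-o(1)}$, the predicted order of the first singular term. The proof compares the cluster, at each scale, with a branching process having finitely many types.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, locally finite, vertex-transitive graph with root $o$ and degree $D$. Under $\P_p$ the edges are open independently with probability $p$, and $K$ is the open cluster of $o$. The {\em survival function}, often written $\theta$, is $g(p):=\P_p(|K|=\infty)$. It is positive above the critical parameter $p_c$ and zero below it.

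On the open interval $(p_c,1)$ the survival function is well understood. It is analytic on $\Z^d$~\cite{GP}, more generally on transitive graphs of polynomial growth~\cite{MP}, and on nonamenable transitive graphs~\cite{HH}. These theorems do not say what happens to the derivatives as $p\downarrow p_c$.

For trees, that question was addressed by Michelen, Pemantle and Rosenberg~\cite{MPR}. They showed that on almost every Galton-Watson tree the survival function has a Taylor expansion at $p_c$, and that its first $k$ derivatives extend continuously to $p_c$, provided the offspring law has enough moments. They contrasted this with the integer lattice, where the exact near-critical behavior was not known. Their argument depends on the independence of disjoint subtrees. Such exact branching structure persists on certain tree-like graphs~\cite{Spa}, but not in general.

For graphs with cycles, the triangle condition~\cite{AN,HS} implies that $g(p)$ lies between two constant multiples of $p-p_c$~\cite{BA}. Orders of magnitude of other slightly supercritical quantities have been found by Hutchcroft~\cite{Hut22} on nonamenable graphs and by Gu, Hutchcroft and Li~\cite{GHL} in high dimensions. Below $p_c$ more is known: Blanc-Renaudie~\cite{BR} obtains the leading term of the susceptibility in high dimensions, with a power-law error. We know of no higher order expansion of $g$ in either setting.

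Write $T_p(x,y):=\P_p(x\conn y)$ and $T:=T_{p_c}$. We work under one of two hypotheses.
\begin{itemize}
\item[(N)] The matrix $T_p$ is bounded on $\ell^2(V)$ for some $p>p_c$.
\item[(Z)] The graph $G$ is a Cayley graph of $\Z^d$ with $d\ge 9$, and $T(x,y)\le C\langle x-y\rangle^{2-d}$, where $\langle x\rangle:=\max(1,|x|)$.
\end{itemize}
Hypothesis (Z) holds for the nearest-neighbor lattice when $d\ge 11$~\cite{Hara,FH} and for sufficiently spread-out lattices when $d\ge9$~\cite{HHS}. Hypothesis (N) is the $L^2$ boundedness condition. It implies nonamenability, and Hutchcroft verified it for hyperbolic graphs and several other families; see~\cite{Hut20}. The general case is the subject of a recent preprint.

\begin{thm}[\cite{OAI}]\label{th:L2}
Every nonamenable transitive graph satisfies {\rm (N)}. \hfill$\Box$
\end{thm}

As in~\cite{MPR}, we say that $g$ is {\em of class $C^k$ from the right} at $p_c$ if $g,g',\ldots,g^{(k)}$ have finite limits as $p\downarrow p_c$.

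\begin{thm}[main results]\label{th:main}
~
\begin{enumerate}[(i)]
\item Under {\rm (N)}, the survival function is of class $C^k$ from the right at $p_c$ for every $k$. Hence $g\in C^\infty([p_c,1))$ on every nonamenable transitive graph.
\item Under {\rm (Z)}, for every $k\ge0$ and $\sigma<(d-4)/2$,
\begin{equation}\label{eq:main}
g^{(k)}(p_c+\ee)=O\big(1+\ee^{\sigma-k}\big)\qquad\text{as }\ee\downarrow0 .
\end{equation}
Consequently $g$ is of class $C^k$ from the right at $p_c$ whenever $d>2k+4$, and there are constants $r_j$, with $r_1>0$, such that for every $\sigma<(d-4)/2$,
$$g(p_c+\ee)=\sum_{1\le j<(d-4)/2}r_j\,\ee^j+O(\ee^\sigma).$$
\end{enumerate}
\end{thm}

\begin{unremarks}
The dimension plays the role that moments of the offspring law play in~\cite{MPR}. On the nearest-neighbor lattice, $g$ is $C^3$ up to $p_c$ for all $d\ge11$, and one more derivative is gained with every two dimensions. The predicted correction-to-scaling exponent above six dimensions is $(d-6)/2$ (see~\cite{AAH}), which corresponds to a singular term of order $\ee^{(d-4)/2}$ in $g$. We therefore expect the range in $(ii)$ to be optimal, but we do not prove this. Theorem~\ref{th:L2} is used only for the second sentence of $(i)$.
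\end{unremarks}

The overall plan is taken from~\cite{MPR}: approximate $g$ accurately by polynomials, bound its derivatives crudely, and interpolate. To obtain the approximation, we fix $\delta$ slightly larger than $p-p_c$, color a density $\delta$ of edges red, and count generations by red edges. Blanc-Renaudie~\cite{BR} uses this decomposition below $p_c$. He approximates a path by a Markov chain of subcritical clusters, proves mixing by local modification, and compares the susceptibility with rational functions that depend on the scale. He also points out that a longer memory does not by itself improve the error, because the red edges on a path are not unique. We avoid this difficulty by cutting the cluster at its bridges. The result is a nonlinear fixed point equation, valid above $p_c$, whose error comes only from long loops in {\em finite} clusters.

Section~\ref{sec:prelim} contains the interpolation lemma, a bound on finite clusters, and the coloring. Section~\ref{sec:branch} derives the fixed point equation. Section~\ref{sec:mix} shows that its linearization has only one critical direction. Section~\ref{sec:proof} solves the equation analytically and proves Theorem~\ref{th:main}. We close with some open questions.

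\section{Constructions, preliminary results, and finite clusters}\label{sec:prelim}

\subsection{A calculus lemma}

\begin{lem}\label{lem:calc}
Let $s>0$ and let $f$ be smooth on $(0,x_0]$. Assume the following as $x\downarrow0$.
\begin{enumerate}[(a)]
\item $f^{(j)}(x)=O(x^{-j-1})$ for each $j\ge1$.
\item For each $\sigma<s$ there is an $n$ such that $f$ is uniformly within $O(x^\sigma)$ on $[x/2,x]$ of a polynomial of degree at most $n$. The polynomial may depend on $x$.
\end{enumerate}
Then $f^{(k)}(x)=O(1+x^{\sigma-k})$ for all $k\ge0$ and $\sigma<s$.
\end{lem}

\begin{proof}
We may assume that $\sigma$ is not an integer. Choose $\sigma'\in(\sigma,s)$, let $n$ correspond to $\sigma'$, and take any $k>\max(n,s)$. Let $F$ be $f$ minus the polynomial. For $j>k$, the Landau-Kolmogorov inequality on an interval $[x-y,x]$ gives
$$|f^{(k)}(x)|\le C\big(y^{-k}\sup|F|+y^{j-k}\sup|f^{(j)}|\big).$$
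Put $y=x^{1+\alpha}$ with $k\alpha=\sigma'-\sigma$. The first term is $O(x^{\sigma-k})$. The second is $O(x^{\alpha(j-k)-k-1})$, which is smaller once $j$ is large. This proves the claim for large $k$. Repeated integration from $x_0$ proves it for the other $k$.
\end{proof}

\subsection{Standing estimates}

Under (N), let $d\ge9$ be an arbitrary fixed integer. Under either hypothesis, put
$$s:=(d-4)/2\ \ge 5/2 .$$
It suffices to prove~\eqref{eq:main} in both cases. We fix $\beta\in(0,1/10]$ and allow constants to depend on $G$, $d$ and $\beta$. We write $A$ for the adjacency matrix, and $G-W$ for $G$ with the vertex set $W$ removed. Inequalities between matrices are entrywise.

Both hypotheses give $T^4\le C$, and Harris's inequality gives $AT,TA\le CT$. In particular the triangle condition holds. We use the following known consequences, for small $\ee>0$:
\begin{equation}\label{eq:known}
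\E_{p_c-\ee}|K|\le C/\ee,\qquad \P_{p_c+\ee}(|K|\ge n)\le C(n^{-1/2}+\ee),\qquad g(p_c+\ee)\ge c\ee .
\end{equation}
See~\cite{AN,AB,BA} and~\cite[Theorem 1.1 and Lemma 2.1]{Hut22}.

Probabilities of edge-disjoint families of paths are always bounded by the van den Berg-Kesten-Reimer inequality~\cite{Rei}, which also applies to colored edges. One instance is the tree-graph inequality~\cite{AN}. It bounds the $k$th moment of $\sum_{y\in K}f(y)$, for $f\ge0$, by a sum of at most $2^kk!$ binary tree diagrams, each having $k$ leaf edges and $k-1$ other edges.

\subsection{Large finite clusters}

\begin{pr}\label{pr:finite}
For every $j$, as $\ee\downarrow0$,
$$\E_{p_c+\ee}\big[|K|^j;\ \ee^{-2-\beta}\le|K|<\infty\big]=O(\ee^j).$$
\end{pr}

\begin{proof}
Under (N), \cite[Theorem 1.1]{Hut22} gives $\P_{p_c+\ee}(n\le|K|<\infty)\le Ce^{-c\ee^2n}$, which is enough. Assume (Z), and put $p=p_c+\ee$, $q=p_c+\ee/2$ and $\Gamma(x,y)=\langle x-y\rangle^{2-d}$. Let $\Cap$ denote simple random walk capacity. It is monotone, each finite $W$ carries a measure $\mu$ of mass $\Cap(W)$ with $\Gamma\mu\le C$, and
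\begin{equation}\label{eq:cap}
\Cap(W)\ge \frac{c|W|^2}{\sum_{x,y\in W}\Gamma(x,y)}\ge c|W|^{1-2/d}.
\end{equation}

\step{Step 1: Edges leading to infinity.} Let $\partial W$ be the set of edges $xy$ with $x\in W$ and $y\notin W$. Let $\Psi(W)$ count those for which $y\conn\infty$ in $G-W$. We claim that
\begin{equation}\label{eq:touch}
\E_q\Psi(W)\ge c\ee\Cap(W).
\end{equation}
Take a finite $V_0\supseteq W$. Let $U$ consist of $W$ and all vertices not connected to $V\setminus V_0$ in $G-W$, and put $F_t(y)=\P_t(y\notin U)$. Conditioning on $U$ does not bias the edges inside $U$. Russo's formula therefore gives, for $t\ge p_c$ and $y\notin W$,
$$F_t'(y)\ge\E_t\sum_{x'y'\in\partial U}\P_{p_c}(y\conn x'\text{ in }U\setminus W),$$
where $U$ is held fixed in the inner probability. By Duminil-Copin and Tassion~\cite{DT}, every finite set $U$ and every $w\in U$ satisfy $\sum_{x'y'\in\partial U}\P_{p_c}(w\conn x'\text{ in }U)\ge1$. Take $w\in W$, split the path at its last visit to $W$, and average over $U$. This gives
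$$1\le\sum_{xy\in\partial W}T(w,x)\big(F_t(y)+F_t'(y)\big).$$
Integrate over $t\in[p_c,q]$ and let $V_0\uparrow V$ to obtain
$$\ee/4\le\sum_{xy\in\partial W}T(w,x)\,\P_q(y\conn\infty\text{ in }G-W).$$
Summing against $\mu(w)$ proves~\eqref{eq:touch}.

\step{Step 2: Finite clusters of large capacity.} We use Hutchcroft's repulsion inequality~\cite[Proposition 2.1]{Hut23}. In the standard coupling, the probability that the $p$-cluster of $o$ is finite and is joined to infinite $q$-clusters by at least $t$ edges of $G$ is at most $((1-p)/(1-q))^t$. Given that the $p$-cluster is $W$, the number of these edges has the $\P_q$-law of $\Psi(W)$. Since $\Psi(W)\le D|W|$, it exceeds half its mean with probability at least $\E_q\Psi(W)/(2D|W|)$. Hence
\begin{equation}\label{eq:repel}
\P_p\big(|K|=n,\ \Cap(K)\ge\kappa\big)\le\frac{Cn}{\ee\kappa}\,e^{-c\ee^2\kappa}.
\end{equation}
For $n\ge\ee^{-3}$, \eqref{eq:cap} and~\eqref{eq:repel} give $\P_p(|K|=n)\le Cn^2e^{-cn^{1/9}}$. Put $n_0=\lceil\ee^{-2-\beta}\rceil$. By~\eqref{eq:repel}, it remains to prove that, outside an event of probability smaller than every power of $\ee$,
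\begin{equation}\label{eq:capK}
n_0\le|K|\le\ee^{-3}\quad\Longrightarrow\quad\Cap(K)\ge cn_0/\log^2(1/\ee).
\end{equation}

\step{Step 3: Proof of \eqref{eq:capK}.} Make each edge blue with probability $p_c-\ee$ and red with probability $2\ee$, and call both colors open. Let $Y_1$ be the blue cluster of $o$. Given $W_i=Y_1\cup\dots\cup Y_i$, let $Y_{i+1}$ be the blue cluster at the far end of a red edge leaving $W_i$. Stop when no such edge exists or $|W_i|\ge n_0$, and call the final set $W$. Each new cluster uses a red edge from among the first $Dn_0$ edges revealed. So there are at most $I:=\lceil5D\ee n_0\rceil$ clusters, except with probability $e^{-c\ee n_0}$.

We first bound the energy between distinct clusters. Put $f_i=\Gamma\one_{W_i}$ and $X_i=\sum_{y\in Y_{i+1}}f_i(y)$, with $X_i=0$ after stopping. Before stopping, $Tf_i\le\Theta:=Cn_0^{4/d}$. Given the past, $Y_{i+1}$ is dominated by an unconditioned blue cluster, whose mean size is at most $\chi:=C/\ee$. The tree-graph inequality bounds the conditional $k$th moment of $X_i$ by $2^kk!\,\Theta^k\chi^{k-1}$. Thus $\exp(X_i/(4\Theta\chi))$ has conditional mean at most $1+1/\chi$. Since $\ee\Theta\to0$,
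$$\P\Big(\sum_{i\le I}X_i\ge n_0\Big)\le\exp\Big(\frac I\chi-\frac{n_0}{4\Theta\chi}\Big)\le e^{-\ee^{-\beta}}.$$

For the energy within a cluster, fix $x$ and put $\psi(z)=\langle z-x\rangle^{4-d}$. Then $T\Gamma(\cdot,x)\le C\psi$ and $T(\psi^2)\le C\psi$. By the tree-graph inequality, the sum of $\Gamma(x,y)$ over $y$ in the blue cluster of $x$ has $k$th moment at most $C^kk!$. Outside an event of the allowed probability, this sum is therefore at most $\log^2(1/\ee)$ for every $x$ within distance $\ee^{-3}$ of $o$.

Together these bounds give $\sum_{x,y\in W}\Gamma(x,y)\le|W|\log^2(1/\ee)+2n_0$ when $|K|\le\ee^{-3}$. Now~\eqref{eq:capK} follows from~\eqref{eq:cap}.
\end{proof}

\begin{cor}\label{cor:crude}
For each $j\ge1$, $g^{(j)}(p_c+\ee)=O(\ee^{-j-1})$.
\end{cor}

\begin{proof}
Write $1-g(p)$ as the sum of $p^{a}(1-p)^{b}$ over the finite values of the subgraph $K$, where $a$ and $b$ count the open and closed edges touching $K$. Put $n=a+b$ and $\Sigma=a/p-b/(1-p)$. Cauchy's estimate on a disc of radius $c/(|\Sigma|+\sqrt n)$ bounds the $j$th derivative of a term by $C(|\Sigma|+\sqrt n)^j$ times that term. When $K$ is explored edge by edge, $\Sigma$ is the value at time $n$ of a martingale with bounded increments. By the maximal Azuma and Cauchy-Schwarz inequalities,
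$$|g^{(j)}(p)|\le C\sum_{i\ge0}2^{ij/2}\,\P_p(2^i\le n<\infty)^{1/2}.$$
Proposition~\ref{pr:finite}, with $\beta\le1/j$, shows that this series converges locally uniformly and is $O(\ee^{-j-1})$.
\end{proof}

\subsection{Colors, balls and types}

From now on $\delta$ is small, and
$$m:=d+1,\qquad J:=5m+1,\qquad L:=\log^2(1/\delta),\qquad r:=\delta/L .$$
A quantity is {\em negligible} if it is smaller than every power of $\delta$. We call $\ee$ {\em admissible} if $\delta^{1+\beta}/2\le\ee\le\delta^{1+\beta}$. All $o(\cdot)$ terms refer to $\delta\to0$, uniformly over admissible $\ee$.

For $0\le\ee\le\delta/2$, let $\P^\ee$ make each edge independently {\em blue} with probability $p_c+\ee-\delta$, {\em red} with probability $\delta$, and closed otherwise. Blue and red edges are open, so the open edges have law $\P_{p_c+\ee}$. Let $\rho(x,y)$ be the least number of red edges on an open path from $x$ to $y$. A path attaining the minimum is a {\em geodesic}, and $\rho(x):=\rho(o,x)$. A {\em trail} is a walk that repeats no edge.

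Define
$$\kk:=\delta\,T_{p_c-\delta/2}\,A,\qquad S(x,y):=\P^{\delta/2}(\rho(x,y)\le10m).$$
Cutting a trail at its first $j$ red edges gives two bounds.
\begin{itemize}
\item An open trail from $x$ to $y$ with between $j$ and $10m$ red edges exists with $\P^\ee$-probability at most $(\kk^jS)(x,y)$. This remains true if the red probability is lowered.
\item One with at least $j$ red edges exists with $\P^0$-probability at most $(\kk^jT)(x,y)$.
\end{itemize}

\begin{lem}\label{lem:diag}
The row and column sums of $\kk$ and of $\delta S$ are at most $C$. Moreover $S\le CT$, $\kk S\le C\delta T^2$, and for $j\in\{d,m\}$,
$$\kk^j\le C\delta^{d/2},\qquad \kk^jT\le C\delta^{d/2-1}.$$
\end{lem}

\begin{proof}
The sums are bounded by~\eqref{eq:known} and $S\le\sum_{j\le10m}\kk^jT_{p_c-\delta/2}$. Closing each red edge with probability $1/2$ turns $\P^{\delta/2}$ into critical percolation. Hence $S\le2^{10m}T$, and the bound on $\kk S$ follows.

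For the last display it suffices to take $j=d$. Under (N), use $\|\kk\|_{2\to2}\le C\delta$. Under (Z), $\kk$ is convolution with a function of bounded sum that is at most $C\delta\langle x\rangle^{2-d}$. Splitting the sum at $|x|=\delta^{-1/2}$ shows that its $\ell^{d/(d-1)}$ norm is at most $C\delta^{1/2}$. Young's inequality gives $\kk^d\le C\delta^{d/2}$. Splitting $T$ at the same radius gives the bound on $\kk^dT$.
\end{proof}

The {\em ball of depth $j$} about $x$ consists of the number $j$, the finite set $B_j(x)=\{y:\rho(x,y)\le j\}$, the function $\rho(x,\cdot)$ on this set, and the states of all edges touching it. The center is not recorded, so any vertex in the blue cluster of $x$ gives the same ball. Conditioning on a ball does not bias the edges that do not touch it.

An {\em exit edge} of a ball $\tau$ is a red edge leaving its vertex set. Let $N(\tau)$ be the number of exit edges, and call the set of their outer endpoints the {\em frontier}. We write $\tau_j$, $B_j$ and $N_j$ for the ball about $o$, its vertex set and its number of exit edges. Revealing blue clusters first and red edges afterwards shows that
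\begin{equation}\label{eq:N}
\E^\ee N_0\le C,\qquad \E^\ee[N_{j+1}\mid\tau_j]\le C\delta\,\E^\ee\big[|B_{j+1}\setminus B_j|\ \big|\ \tau_j\big]\le C'N_j .
\end{equation}

A {\em type} is an orbit of balls under the automorphisms of $G$. For a type $t$ of depth $j$, let $\pi(t)$ be the $\P^0$-probability that $\tau_j$ has type $t$. Let $\T$ be the finite set of types with depth in $[m,2m]$, at most $L\delta^{-2}$ edges, and $1\le N\le L/\delta$. Functions on $\T$ are extended by zero to other types, and carry the norms
$$\|f\|:=\max_{t\in\T}\frac{|f(t)|}{N(t)},\qquad\|f\|_1:=\sum_{t\in\T}\pi(t)|f(t)| .$$
By~\eqref{eq:N}, $\|f\|_1\le C\|f\|$.

If $\tau_j$ has $a_j$ blue edges and $b_j$ closed edges, put
$$\Sigma_j:=\frac{a_j}{p_c-\delta}-\frac{b_j}{1-p_c},\qquad
\Lambda_j(\lambda):=\Big(1+\frac\lambda{p_c-\delta}\Big)^{a_j}\Big(1-\frac\lambda{1-p_c}\Big)^{b_j}.$$
Thus $\Lambda_j(\ee)$ is the likelihood ratio of $\tau_j$ under $\P^\ee$ and $\P^0$. Let $H$ be the graph formed by the open edges touching $B_J$. The {\em good event} $\G$, which depends only on $\tau_J$, is the intersection of three events.
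\begin{itemize}
\item[(G1)] No closed trail in $H$ has $m$ or more red edges.
\item[(G2)] At most $L\delta^{-2}$ edges touch $B_J$, and at most $L/\delta$ of them are red.
\item[(G3)] $|\Sigma_j|\le L/\delta$ for all $j\le J$.
\end{itemize}
Under (G2) and (G3), for $j\le J$ and complex $\lambda$ with $|\lambda|\le r$,
\begin{equation}\label{eq:LR}
|\log\Lambda_j(\lambda)|\le C|\lambda|/r .
\end{equation}

\begin{lem}\label{lem:good}
For $0\le\ee\le\delta^{1+\beta}$, the $\P^\ee$-probability that {\rm (G2)} or {\rm (G3)} fails is negligible, and $\P^\ee(\G^c)\le C\delta^s$. Moreover,
\begin{equation}\label{eq:bad}
\E^0\big[\one_{\G^c}|B_J|\big]\le CL\delta^{s-2},\qquad
\E^0\big[\one_{\G^c}\,\#\{\text{red edges of }H\}\big]\le CL\delta^{s-1}.
\end{equation}
\end{lem}

\begin{proof}
The tree-graph inequality, applied to a tree of geodesics, gives $\E^\ee|B_J|^k\le2^kk!\,(C/\delta)^{2k-1}$. So $\delta^2|B_J|$ has a bounded exponential moment. In particular, at most $L\delta^{-2}/2$ edges touch $B_J$, except with negligible probability.

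Reveal the edges of $\tau_0,\tau_1,\ldots$ one at a time. Their states are i.i.d., and the $\Sigma_j$ are values of a random walk with bounded steps and drift $O(\ee)$. The Chernoff and maximal Hoeffding bounds show that (G2) and (G3) hold except with negligible probability.

If (G1) fails, follow a geodesic from $o$ until it first meets the offending trail, at $w$ say. The $\P^0$-probability of this is at most $\sum_wS(o,w)(\kk^mT)(w,w)\le C\delta^{s}$, and~\eqref{eq:LR} transfers the bound to $\P^\ee$. Finally, \eqref{eq:bad} follows by splitting according to (G2), using Cauchy-Schwarz where (G2) fails.
\end{proof}

\section{An approximate branching process}\label{sec:branch}

\subsection{Cut edges and the mean operator}\label{ss:cut}

Deleting the bridges of a finite connected graph leaves its {\em blocks}, which may be single vertices. Bridges are oriented away from the root. The {\em entry} of a block is the vertex through which it is reached from the root. Any two vertices in a block lie on a closed trail. Hence, on $\G$, two vertices in the same block of $H$ are at $\rho$-distance less than $m$.

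Assume that $\G$ occurs. A {\em cut edge} is a bridge $e=(x,y)$ of $H$ with $\rho(y)>3m$, such that no bridge between $o$ and $e$ has this property. The entry of the block containing $x$ has $\rho\le3m$, so $\rho(y)\le4m$. For the same reason, every frontier vertex of $\tau_J$ lies beyond a cut edge. Cut edges are of two kinds.
\begin{enumerate}[(a)]
\item $\rho(x)=3m$ and $e$ is red. In this case we set $w=x$.
\item $\rho(x)>3m$. Then the entry $w$ of the block containing $x$ has $2m+1<\rho(w)\le3m$. It is joined to $x$ by two edge-disjoint paths in that block, each having between $1$ and $m$ red edges.
\end{enumerate}
In both cases the listed edges are disjoint from a geodesic to $w$. They contribute at most
$$\cc(w,x):=\delta\,\one_{w=x}+(\kk S)(w,x)\,S(w,x)$$
to a diagram. Since $T^3\le C$, the row and column sums of $\cc$ are at most $C\delta$.

The {\em cap} $\tau_e$ of a cut edge is the ball of depth $J-\rho(y)\in[m,2m]$ about $y$, in the configuration where $e$ is declared closed. Its vertices are the vertices of $B_J$ beyond $e$. The caps are therefore determined by $\tau_J$, their frontiers partition the frontier of $\tau_J$, and $\sum_eN(\tau_e)=N_J$. Every cap with $N\ge1$ has its type in $\T$.

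We regard the caps as the offspring of $\tau_j$, for $m\le j\le2m$. The corresponding mean operator is
$$\LL f(\tau):=\E^0\Big[\one_\G\sum_ef(\tau_e)\ \Big|\ \tau_j=\tau\Big],\qquad\tau\in\T,$$
where $j$ is the depth of $\tau$. The right side depends only on the type of $\tau$. Define also
$$\xi(\tau):=\delta\,\E^0\big[\#\{x:\rho(x)=3m\}\ \big|\ \tau_j=\tau\big].$$
By~\eqref{eq:N},
\begin{equation}\label{eq:xi}
\LL N\le C_1\xi\le CN .
\end{equation}

\begin{lem}\label{lem:kernel}
For every $f$ we have $\|\LL f\|_1\le C\|f\|_1$ and $\|\LL f\|\le C\|f\|_1+\delta^{1/3}\|f\|$.
\end{lem}

\begin{proof}
Fix an oriented edge $e=(x,y)$ and a ball $\tau'$ about $y$, with vertex set $Y$. For $e$ to be a cut edge with cap $\tau'$, the edges other than $e$ that touch $Y$ must agree with $\tau'$. This has probability at most $C\P^0(\tau')$. A geodesic to $w$ and the configuration in (a) or (b) must also be present, on other edges. Summing over $e$ and $\tau'$, the expected number of caps of type $t$ is at most
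$$C\pi(t)\sum_{w,x}S(o,w)\,\cc(w,x)\le C\pi(t).$$
This proves the first bound.

Now condition on $\tau\in\T$, with vertex set $X$. For caps not adjacent to $X$ the same argument applies, with the geodesic started at a frontier vertex of $\tau$. These caps contribute at most $CN(\tau)\|f\|_1$ to $|\LL f(\tau)|$.

The other caps contribute at most $\|f\|$ times the expected number of their exit edges. Let $z$ be a vertex of such a cap that is adjacent to $X$. A geodesic to an exit edge of the cap leaves a geodesic to $z$ for the last time at some vertex $w'$ of the cap. The portion from the frontier of $\tau$ to $w'$ has at least $m$ red edges. The branch from $w'$ through the exit edge contributes at most $D\delta\sum_{z'}S(w',z')\le C$. There are at most $L\delta^{-2}$ choices of $z$, so the expected number is at most
$$CN(\tau)\,L\delta^{-2}\max\kk^mS^2\le CL\delta^{d/2-4}N(\tau)\le\delta^{1/3}N(\tau).\qedhere$$
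\end{proof}

\subsection{Long loops in finite clusters}

Call a cluster {\em treelike} if it contains no closed trail with $m$ or more red edges. A {\em long contact} is an ordered pair of neighbors $(x,y)$ with $m\le\rho(x,y)<\infty$. Let $\Upsilon$ be the number of long contacts in $K$.

\begin{lem}\label{lem:loops}
For admissible $\ee$,
$$\P^\ee(K\text{ is finite and not treelike})+\E^\ee\big[\min(1,\ee\Upsilon);\ K\text{ finite and treelike}\big]\le C\delta^{s-6\beta}.$$
\end{lem}

\begin{proof}
Put $n=\ee^{-2-\beta}$. By Proposition~\ref{pr:finite} we may replace ``finite'' by ``of size at most $n$''. By~\eqref{eq:known}, $\E^\ee\min(|K|,n)\le C\ee n$.

\step{Step 1: Hypothesis (N).} Suppose that $K$ is not treelike or has a long contact. After adding at most one edge, it contains a closed trail with at least $m$ red edges. Let $w$ be the entry of the block containing this trail. Two edge-disjoint paths join $w$ to the trail. Hence some closed trail through $w$ has at least $m/2$ red edges, and all but at most one of its edges are open. For a given $w$ this has probability at most $C\delta^{m/2}$, because $T_{p_c+\ee}$ and $A$ are bounded on $\ell^2$.

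Either $w=o$, or $w$ is the head of a bridge. In the second case, close the bridge and condition on the resulting cluster of $o$. This cluster has size at most $n$, is adjacent to $w$, and is avoided by the trail. The total probability is at most $C\ee n\,\delta^{m/2}\le\delta^s$. For the rest of the proof, assume (Z).

\step{Step 2: One long contact.} Fix neighbors $x,y$. We claim that, even if the red probability is lowered,
\begin{equation}\label{eq:contact}
\P\big((x,y)\text{ is a long contact of a treelike cluster of size at most }n\big)\le\kappa:=C\delta^{d/2}\ee n .
\end{equation}
The case $\rho(x,y)\le J$ contributes at most $(\kk^mS)(x,y)\le C\delta^{d/2-1}\le\kappa$.

If $\rho(x,y)>J$, root the cluster at $x$ and argue as in Section~\ref{ss:cut}. There is a first bridge $(x',y')$ between $x$ and $y$ with $\rho(x,y')>3m$, and it is of kind (a) or (b). Close it and condition on the resulting cluster of $y$. This cluster contains $y'$, has size at most $n$, and is avoided by the paths on the near side. The contribution is therefore at most
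$$C\sum_{w,\ x'\sim y'}(\kk^mS)(x,w)\,\cc(w,x')\,\P\big(y\conn y',\ \text{cluster size at most }n\big)\le C\delta^{d/2-1}\cdot\delta\cdot\ee n .$$
This proves~\eqref{eq:contact}.

By translation invariance, for any covariant family of events $\mathcal E_x$,
\begin{equation}\label{eq:mtp}
\E\Big[\sum_{x\in K}\one_{\mathcal E_x};\ |K|\le n\Big]\le n\,\P(\mathcal E_o).
\end{equation}
Hence the second term in the lemma is at most $C\ee n\kappa\le C\delta^{s-6\beta}$, up to a negligible error.

\step{Step 3: Long closed trails.} Give the red edges independent uniform times in $[0,1]$ and insert them in that order. If $|K|\le n$ and $K$ is not treelike, some edge $xy$ of $K$ is the first to create a closed trail with $m$ or more red edges. Just before its insertion, $x$ and $y$ lie in one treelike cluster of size at most $n$.

Suppose they form a long contact at that moment. Integrating~\eqref{eq:contact} over the insertion time shows that, for given $x$ and $y$, this has probability at most $C\delta\kappa$.

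Otherwise they are joined by a path with fewer than $m$ red edges. The new trail stays in the blocks met by this path, and hence in $B_{2m}(x)$. So a red edge at $x$ lies on a closed trail in $B_{2m}(x)$ with at least $m-1=d$ further red edges. For given $x$, this has $\P^0$-probability at most $\delta(A\kk^dT)(x,x)\le C\delta^{d/2}$. The same bound holds under $\P^\ee$, by~\eqref{eq:LR} and Lemma~\ref{lem:good}.

By~\eqref{eq:mtp}, the total probability is at most $Cn(\delta\kappa+\delta^{d/2})\le C\delta^{s-6\beta}$.
\end{proof}

\subsection{The fixed point equation}

We include a field $h\in\{0,\ee^2\}$. The nonzero value will be used only to show that a certain quadratic coefficient is not too small. For a vertex set $W$, put $\zeta(W)=e^{-h|W|}$ if $W$ is finite and $\zeta(W)=0$ otherwise. Put $M:=1-\E^\ee\zeta(K)$. Then $M=g(p_c+\ee)$ when $h=0$, and $M\le C\ee$ in both cases by~\eqref{eq:known}.

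For disjoint sets $F$ and $W$, let $\ZZ(F,W)$ be the $\P^\ee$-expectation of $\zeta$ applied to the union of the open clusters of $F$ in $G-W$. It increases with $W$. Harris's inequality gives
\begin{equation}\label{eq:harris}
\ZZ(F\cup F',W)\ge\ZZ(F,W)\,\ZZ(F',W),\qquad\ZZ(F,W)\ge(1-M)^{|F|}.
\end{equation}
For a ball $\tau$ with vertex set $X$ and frontier $F$, define $u_h(\tau):=1-\ZZ(F,X)$. Thus $0\le u_h\le MN$, and $u_0(\tau)$ is the conditional probability of survival given $\tau$.

For complex $|\lambda|<r$ and a complex function $v$ on $\T$, define
$$\Phi_{\lambda,h}(v)(\tau):=\E^0\Big[\one_\G\,\frac{\Lambda_J(\lambda)}{\Lambda_j(\lambda)}\Big(1-e^{-h|B_J\setminus B_j|}\prod_e\big(1-v(\tau_e)\big)\Big)\ \Big|\ \tau_j=\tau\Big].$$
When $\lambda=\ee$, the likelihood ratio turns this into a conditional expectation under $\P^\ee$.

On $\G$ we have $\sum_e|v(\tau_e)|\le\|v\|/r$. By~\eqref{eq:LR} and~\eqref{eq:xi}, the map $(\lambda,v)\mapsto\Phi_{\lambda,0}(v)$ is holomorphic for $|\lambda|,\|v\|<r$, with $\|\Phi_{\lambda,0}(v)\|\le C\|v\|$. Its derivative in $v$ at $(0,0)$ is $\LL$. Cauchy's estimate gives, in operator norm,
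\begin{equation}\label{eq:cauchy}
\|D_v\Phi_{\lambda,0}(v)-\LL\|\le C(|\lambda|+\|v\|)/r\qquad\text{for }|\lambda|,\|v\|\le r/2 .
\end{equation}

\begin{pr}\label{pr:fixed}
Let $\ee$ be admissible, let $h\in\{0,\ee^2\}$, and put $\eta:=\delta^{s-7\beta}$. Then $\|u_h-\Phi_{\ee,h}(u_h)\|_1\le\eta$. Moreover, there is a function $v_h:\T\to[0,1]$ with
$$\|v_h\|\le C\ee,\qquad\|v_h-u_h\|_1\le C\eta,\qquad\|v_h-\Phi_{\ee,h}(v_h)\|\le C\eta .$$
\end{pr}

\begin{proof}
Let $F$ be the frontier of $\tau_J$. We have the exact identity
$$1-u_h(\tau_j)=\E^\ee\big[e^{-h|B_J\setminus B_j|}\,\ZZ(F,B_J)\ \big|\ \tau_j\big].$$
Condition on a value of $\tau_J$ in $\G$. List the cut edges as $e_1,e_2,\ldots$, and let the $i$th cap have vertex set $Y_i$ and frontier $F_i$. We compare $\ZZ(F,B_J)$ with $\prod_i\ZZ(F_i,Y_i)=\prod_i(1-u_h(\tau_{e_i}))$.

\step{Step 1: Two inequalities.} By~\eqref{eq:harris} and monotonicity, $\ZZ(F,B_J)\ge\prod_i\ZZ(F_i,Y_i)$.

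For the other direction, put $W_1=B_J$. Let $K_i$ be the union of the clusters of $F_i\setminus W_i$ in $G-W_i$, and put $W_{i+1}=W_i\cup K_i$. The sets $K_i$ partition $K\setminus B_J$. Let $\Delta_i$ be the set of vertices of $W_i\setminus Y_i$ that belong to $F_i$ or are adjacent to $K_i$.

Hold $W_i$ fixed and consider a fresh percolation on $G-Y_i$, defining $K_i$ from its restriction to $G-W_i$. Look at the last visit of an open path to $K_i$. This shows that the clusters of $F_i$ are covered by $K_i$ and the clusters of $\Delta_i$ in $G-Y_i-K_i$. By~\eqref{eq:harris},
$$\ZZ(F_i,Y_i)\ge\E^\ee\big[\zeta(K_i)(1-M)^{|\Delta_i|}\ \big|\ \tau_J,W_i\big].$$
Applying these bounds from the last index to the first gives
\begin{equation}\label{eq:sandwich}
0\le\ZZ(F,B_J)-\prod_i\ZZ(F_i,Y_i)\le\E^\ee\Big[\one_{|K|<\infty}\min\Big(1,M\sum_i|\Delta_i|\Big)\ \Big|\ \tau_J\Big].
\end{equation}

\step{Step 2: The error in $\|\cdot\|_1$.} A cycle through $e_i$ must use an exit edge of its cap, and so has more than $m$ red edges. If $K$ is treelike, each $e_i$ is therefore a bridge of $K$. Then $K_i$ and $F_i$ lie beyond $e_i$, while $W_i\setminus Y_i$ does not. Every vertex of $\Delta_i$ thus forms a long contact with a neighbor in $K_i$, and $\sum_i|\Delta_i|\le\Upsilon$.

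By~\eqref{eq:sandwich} and Lemmas~\ref{lem:good} and~\ref{lem:loops}, the mean of $|u_h-\Phi_{\ee,h}(u_h)|$ under $\P^\ee$ is at most $C\delta^{s-6\beta}$ at each depth. This function is at most $1$. Types with $|\Sigma_j|>L/\delta$ have negligible $\pi$-measure, and~\eqref{eq:LR} applies to the other types in $\T$. The first assertion follows.

\step{Step 3: Improving the norm.} Let $v^{(i)}$ be the $i$th iterate of $u_h$ under $\Phi_{\ee,h}$. It takes values in $[0,1]$. By~\eqref{eq:N}, $\|v^{(i+1)}\|\le C\|v^{(i)}\|+Ch/\delta$, so $\|v^{(i)}\|\le C_i\ee$.

The differences $f_i=|v^{(i+1)}-v^{(i)}|$ satisfy $f_{i+1}\le C\LL f_i$ and $\|f_0\|\le1$. Lemma~\ref{lem:kernel} gives $\|f_i\|_1\le C_i\eta$ and $\|f_i\|\le C_i(\eta+\delta^{i/3})$. Take $v_h=v^{(2d)}$.
\end{proof}

\section{Mixing of the types}\label{sec:mix}

We now show that removing a rank one piece from $\LL$ leaves an operator with a bounded resolvent at $1$. The argument is a version of Nummelin's splitting~\cite{Num}, with a minorization obtained by local modification.

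\begin{pr}\label{pr:mix}
There are a function $a\ge0$ on $\T$ with $\|a\|\le C$, and a set $\T_*\subseteq\T$, with the following properties. Put $b(f):=\sum_{t\in\T_*}\pi(t)f(t)$ and $Qf:=\LL f-b(f)\,a$. Then for small $\delta$:
\begin{enumerate}[(i)]
\item $b(u_0)\ge c\ee$ for admissible $\ee$, and $b(\xi)\ge c$;
\item $1-Q$ is invertible, and $\|(1-Q)^{-1}\|\le C$;
\item $b\big((1-Q)^{-1}f\big)\ge b(f)-o(\|f\|)$ for $f\ge0$.
\end{enumerate}
\end{pr}

\begin{proof}
Call $f$ {\em small} if $\|f\|=O(1)$ and $\|f\|_1=o(1)$. We will choose a constant $\alpha>0$, then an integer $R$, and finally let $\delta\to0$. Until Step~5, a constant depends on $R$ only if it carries that subscript.

\step{Step 1: The set $\T_*$.} Let $\Pi=A/D$. For a type $t$ of depth $2m$, define
$$\iota(t):=\sum_y(T\Pi^R)(z,y)\ \P^0\big(z\in B_{2m}(y)\ \big|\ \text{the ball about $y$ has type }t\big).$$
By transitivity this does not depend on $z$. Let $\T_*$ consist of the types in $\T$ of depth $2m$ with $\iota(t)\le\alpha$.

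If $\tau'$ is the ball of depth $2m$ about $y$, then a tree of geodesics to $z$ and to an exit edge gives
\begin{equation}\label{eq:biased}
\E^0\big[N(\tau');\ z\in B_{2m}(y)\big]\le CS^2(y,z).
\end{equation}
Therefore $\sum_t\pi(t)N(t)\iota(t)\le C(T\Pi^RT^2)(o,o)$. The rows of $T$ and $T^2$ lie in $\ell^2$, and $\Pi^R\to0$ weakly on an infinite connected regular graph. Given $\alpha$, we can thus choose $R$, independently of $\delta$, so that the sum is at most $\alpha/4$.

For admissible $\ee$, put $\phi:=u_0/g(p_c+\ee)$. Then $0\le\phi\le N$. Proposition~\ref{pr:fixed} and~\eqref{eq:cauchy} show that $\LL\phi-\phi$ is small. Since $\E^\ee u_0(\tau_{2m})=g(p_c+\ee)$, Lemma~\ref{lem:good} and~\eqref{eq:LR} show that $\pi\phi$ has sum $1-o(1)$ over the types in $\T$ of depth $2m$. Those with $\iota>\alpha$ contribute at most $1/4$. Hence
\begin{equation}\label{eq:bphi}
b(\phi)\ge1/2 .
\end{equation}
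Together with $C_1\xi\ge\LL\phi$, this proves $(i)$.

\step{Step 2: Candidates.} Call an oriented red edge $e=(x',y')$ a {\em candidate with ball $\tau'$} if the following two conditions hold.
\begin{itemize}
\item With $e$ closed, the ball of depth $2m$ about $y'$ is $\tau'$, and its vertex set $Y$ contains neither $o$ nor $x'$.
\item In $G-Y$, the $\rho$-distance from $o$ to $x'$ is $3m$.
\end{itemize}
Any cycle through a candidate uses an exit edge of $\tau'$, and so has more than $2m$ red edges. On $\G$, a candidate is therefore a bridge of $H$ separating $Y$ from $o$. It follows that $\rho(x')=3m$, and that $e$ is a cut edge with cap $\tau'$.

Let $\LL^*(\tau,t)$ be the conditional expectation under $\P^0$, given $\tau$, of the number of candidates whose ball has type $t\in\T_*$. Viewing $\LL$ as a matrix, we have $\LL\ge\LL^*-\mathcal E_0$ on $\T\times\T_*$, where $\mathcal E_0$ counts the candidates on $\G^c$. Candidates are red edges of $H$, and $N\le L/\delta$ on $\T$. So~\eqref{eq:bad} gives
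$$\|\mathcal E_0N\|_1\le CL^2\delta^{s-2}=o(1).$$

\step{Step 3: Attaching a ball.} Take two independent configurations with law $\P^0$. In the first, consider a vertex $x$ with $\rho(x)=3m$. In the second, whose red distance we denote by $\rho'$, consider the ball $\tau'$ of depth $2m$ about a vertex $y$ with $\Pi^R(x,y)>0$. Let $Y$ be its vertex set. There are four obstructions to joining the two.
\begin{itemize}
\item[$E_1$:] A chosen geodesic from $o$ to $x$ meets $Y$ outside $B_{2m}$.
\item[$E_2$:] The set $Y$ meets $B_{2m}$ or is adjacent to it.
\item[$E_3$:] Some $z$ within graph distance $R$ of $x$ has $\rho(z)<3m$.
\item[$E_4$:] Some $z$ within graph distance $R$ of $y$ has $1\le\rho'(y,z)\le2m$.
\end{itemize}
We claim that for $\tau\in\T$ and $t\in\T_*$,
\begin{equation}\label{eq:surgery}
\LL^*(\tau,t)\ge c_R\,\delta\sum_{x,y}\Pi^R(x,y)\,\P\big(\rho(x)=3m,\ \tau'\text{ has type }t,\ \text{no }E_i\text{ occurs}\ \big|\ \tau\big).
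\end{equation}

To see this, fix $x$, $y$ and a value of $\tau'$ that contribute to the sum. Take a shortest path in $G$ from $x$ to $y$, and let $e=(x',y')$ be the edge by which it first enters $Y$. Since $E_4$ does not occur, $y'$ lies in the blue cluster of $y$. Thus $\tau'$ is also the ball about $y'$, and $e$ is closed in $\tau'$.

Restrict the first configuration to $G-Y$. If $E_1$, $E_2$ and $E_3$ do not occur, then in this restriction $x$ is at $\rho$-distance $3m$ from $o$. Every vertex on the segment from $x$ to $x'$ is at $\rho$-distance at least $3m$. Recolor this segment blue. The ball $\tau$ is unchanged, and $x'$ is now at distance exactly $3m$ in $G-Y$. Recoloring at most $R$ edges costs a factor $c_R$ in probability.

The edges touching $Y$ are independent of $\tau$ and of the configuration on $G-Y$. With probability at least $\delta\P^0(\tau')$, they agree with $\tau'$ except that $e$ is red. In that case $e$ is a candidate with ball $\tau'$. Each pair $(e,\tau')$ arises from at most $C_R$ pairs $(x,y)$, which proves~\eqref{eq:surgery}.

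\step{Step 4: The obstructions are rare.} If the obstructions are ignored, the right side of~\eqref{eq:surgery} equals $c_R\,\xi(\tau)\pi(t)$. We bound what each one removes, omitting the factor $c_R$.

For $E_1$, split the part of the geodesic outside $\tau$ at a vertex $z\in Y$. With $z_0$ ranging over the frontier of $\tau$, the amount removed is at most
$$C\delta\sum_{z_0,z}S(z_0,z)\,\pi(t)\iota(t)\le C_2\,\alpha N(\tau)\pi(t).$$

Let $\mathcal E_1(\tau,t)$ be the amount removed by the other three. We show that $\|\mathcal E_1N\|_1=o(1)$. For this we average over $\tau$ and weight $\tau'$ by $N(\tau')$.

For $E_2$, choose $z\in B_{2m}$ within distance $1$ of $Y$. Let $w$ be the last vertex of the geodesic to $x$ that lies on a geodesic to $z$. There are at least $m$ red edges between $w$ and $x$. By~\eqref{eq:biased} and Lemma~\ref{lem:diag}, the contribution is at most
$$C\delta\sum_wS(o,w)\,\big(\kk^mS\,\Pi^RS^2(1+A)S\big)(w,w)\le C\delta^{d/2-4}.$$

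For $E_3$, define $w$ in the same way from the vertex $z$ in that event. There is now at least one red edge between $w$ and $x$, and $S(z,w)\le C_RT(x,w)$. The contribution is at most
$$C_R\,\delta\sum_wS(o,w)\,(\kk ST)(w,w)\le C_R\,\delta .$$

For $E_4$, the geodesic from $y$ to $z$ has a red edge. It lies either before or after the point where the branch to an exit edge leaves. Hence
$$\E[N(\tau');E_4]\le C\sum_z(\kk S^2+S\kk S)(y,z)\le C_R\,\delta ,$$
where the sum is over $z$ within distance $R$ of $y$. Since $\|\xi\|_1\le C$, this contribution is also at most $C_R\delta$.

\step{Step 5: Contraction.} Choose $\alpha=1/(2C_1C_2)$, and then $R$ as in Step~1. Put $a:=c_R(\xi-C_2\alpha N)_+$. Let $Q_-$ and $|Q|=Q+2Q_-$ be the entrywise negative part and absolute value of $Q$. Steps~2--4 show that $Q_-\le\mathcal E_0+c_R\mathcal E_1$. Since also $Q_-N\le b(N)a$, the function $Q_-N$ is small. By~\eqref{eq:xi},
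$$\LL N\le(C_1/c_R)\,a+N/2 .$$
Put $U=N+C_3\phi$ with $C_3=2C_1/c_R$, so that $N\le U\le(1+C_3)N$. By~\eqref{eq:bphi}, there is a small function $f_*\ge0$ with
$$|Q|U\le N/2+C_3\phi+f_*\le(1-c)U+f_* .$$
By Lemma~\ref{lem:kernel}, $|Q|$ is bounded and maps small functions to functions of norm $o(1)$. Hence, for each fixed $j$,
$$|Q|^jU\le\big(C(1-c)^{j-1}+o(1)\big)U .$$
For a suitable fixed $j$ and small $\delta$, we obtain $\big\||Q|^j\big\|\le1/2$. The Neumann series for $(1-Q)^{-1}$ and $(1-|Q|)^{-1}$ therefore converge and have bounded norms. This proves $(ii)$.

Finally,
$$(1-Q)^{-1}f=(1-|Q|)^{-1}f-2(1-|Q|)^{-1}Q_-(1-Q)^{-1}f .$$
When $f\ge0$, the first term is at least $f$. The second is bounded in absolute value by $\|f\|$ times a small function. This proves $(iii)$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}: behavior at criticality}\label{sec:proof}

\begin{thm}\label{th:approx}
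For every small $\delta$ there is a holomorphic function $g_\delta$ on the disc $|\lambda|<\delta^{1+\beta/2}$, with $|g_\delta|\le1$, such that for every admissible $\ee$,
$$|g(p_c+\ee)-g_\delta(\ee)|\le C\delta^{s-8\beta}.$$
\end{thm}

\begin{proof}
We carry out a Lyapunov-Schmidt reduction of the equation $v=\Phi_{\lambda,0}(v)$. Note that $\eta=o(\ee^2/\delta)$, because $s\ge5/2$ and $\beta\le1/10$.

\step{Step 1: Reduction to one variable.} For a complex number $\nu$, consider the equation
\begin{equation}\label{eq:LS}
v=(1-Q)^{-1}\big[\Phi_{\lambda,0}(v)-\LL v+\nu a\big].
\end{equation}
By~\eqref{eq:cauchy} and Proposition~\ref{pr:mix}$(ii)$, for $|\lambda|,|\nu|<c'r$ the right side is a $1/2$-contraction of a ball $\|v\|\le cr$. Its fixed point $\vv(\lambda,\nu)$ is holomorphic, is $C$-Lipschitz in $\nu$, and vanishes at $\nu=0$. Therefore
$$\gamma(\lambda,\nu):=\frac{b(\vv(\lambda,\nu))}{\nu}-1$$
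is holomorphic and bounded on this bidisc. On the bidisc of half the radius, its first derivatives are $O(1/r)$ and its second derivatives are $O(1/r^2)$.

Let $\ee$ be admissible. Take $v_h$ from Proposition~\ref{pr:fixed}, and put
$$\nu_h:=b(v_h)\in[0,C\ee],\qquad f_h:=v_h-\Phi_{\ee,0}(v_h).$$
Then $v_h$ satisfies~\eqref{eq:LS} at $(\ee,\nu_h)$, with $f_h$ added inside the bracket. On functions of norm $O(\ee)$, the map $\Phi_{\ee,0}-\LL$ has Lipschitz constant $O(\ee/r)=o(1)$. Hence
\begin{equation}\label{eq:stable}
v_h-\vv(\ee,\nu_h)=(1-Q)^{-1}f_h+o(\|f_h\|).
\end{equation}
Applying $b$ gives
\begin{equation}\label{eq:reduced}
-\nu_h\,\gamma(\ee,\nu_h)=b\big((1-Q)^{-1}f_h\big)+o(\|f_h\|).
\end{equation}

\step{Step 2: Zero field.} When $h=0$ we have $\|f_0\|\le C\eta$, and $\nu_0\ge c\ee$ by Proposition~\ref{pr:mix}$(i)$. So~\eqref{eq:reduced} gives
\begin{equation}\label{eq:zero}
|\gamma(\ee,\nu_0)|\le C\eta/\ee=o(\ee/\delta).
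\end{equation}

\step{Step 3: Nondegeneracy.} When $h=\ee^2$ we have $\|f_h-f\|\le C\eta$, where
$$f(\tau):=\E^\ee\Big[\one_\G\big(1-e^{-h|B_J\setminus B_j|}\big)\prod_e\big(1-v_h(\tau_e)\big)\ \Big|\ \tau_j=\tau\Big]\ge0 .$$
By~\eqref{eq:N}, $\|f\|\le Ch/\delta$. On $\G$, both $h|B_J|$ and $\sum_ev_h(\tau_e)$ are $o(1)$. Using~\eqref{eq:LR}, \eqref{eq:bad} and Proposition~\ref{pr:mix}$(i)$,
$$b(f)\ge\frac h2\Big(\frac{b(\xi)}\delta-CL\delta^{s-2}\Big)\ge\frac{c\ee^2}\delta .$$
Proposition~\ref{pr:mix}$(iii)$ and~\eqref{eq:reduced} now give $|\gamma(\ee,\nu_h)|\ge c\ee/\delta$.

Compare this with~\eqref{eq:zero}. Since $|\nu_h-\nu_0|\le C\ee$, there is a point with coordinates $O(\ee)$ at which $\partial_\nu\gamma$ takes a value $\gamma_*$ with $|\gamma_*|\ge c/\delta$. The bound on second derivatives then shows that
\begin{equation}\label{eq:slope}
\partial_\nu\gamma=(1+o(1))\,\gamma_*\qquad\text{for }|\lambda|,|\nu|\le\delta^{1+\beta/4}.
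\end{equation}

\step{Step 4: The analytic branch.} For $|\lambda|<\delta^{1+\beta/2}$, \eqref{eq:zero} and the bound on first derivatives give $|\gamma(\lambda,0)|\le CL\delta^{\beta/2}$. On the circle $|\nu|=\delta^{1+\beta/4}$ we have $|\gamma_*\nu|\ge c\delta^{\beta/4}$. By~\eqref{eq:slope} and Rouch\'e's theorem, $\gamma(\lambda,\cdot)$ has exactly one zero $\nu(\lambda)$ inside this circle. It is simple, and so depends holomorphically on $\lambda$. Define
$$g_\delta(\lambda):=\E^0\big[\one_\G\,\Lambda_J(\lambda)\,\vv(\lambda,\nu(\lambda))(\tau_m)\big].$$
This is a finite sum of holomorphic functions. It is bounded by $1$ because $\|\vv\|\le C|\nu|$.

For admissible $\ee$, \eqref{eq:zero} and~\eqref{eq:slope} give $|\nu_0-\nu(\ee)|\le C\eta\delta/\ee$. Combining this with~\eqref{eq:stable} and Proposition~\ref{pr:fixed},
$$\|u_0-\vv(\ee,\nu(\ee))\|_1\le C\eta\,\delta^{-\beta}.$$
Finally, $g(p_c+\ee)=\E^\ee u_0(\tau_m)$, and this differs from $\E^0[\one_\G\Lambda_J(\ee)u_0(\tau_m)]$ by at most $\P^\ee(\G^c)\le C\delta^s$. The theorem follows.
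\end{proof}

\noindent{\sc Proof of Theorem~\ref{th:main}:}
We apply Lemma~\ref{lem:calc} to $f(x)=g(p_c+x)$. Hypothesis (a) is Corollary~\ref{cor:crude}.

For (b), take $\sigma<s$ and choose $\beta$ so small that $s-8\beta\ge\sigma(1+\beta)$. Given a small $x$, define $\delta$ by $x=\delta^{1+\beta}$. Every point of $[x/2,x]$ is then admissible, so $f$ is within $Cx^\sigma$ of $g_\delta$ on this interval. By Cauchy's estimate, $g_\delta$ is within $C\delta^{\beta n/2}$ there of its Taylor polynomial of degree $n$ at the origin. Any fixed $n\ge2s/\beta$ makes this $O(x^\sigma)$. Thus~\eqref{eq:main} holds under both hypotheses.

If $k<s$, choose $\sigma\in(k,s)$. Then $g^{(k+1)}$ is integrable near $p_c$, so $g$ is of class $C^k$ from the right. Under (N) the integer $d$ is arbitrary, so this holds for every $k$. Together with analyticity on $(p_c,1)$~\cite{HH} and Theorem~\ref{th:L2}, this proves $(i)$.

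Under (Z), the condition $k<s$ reads $d>2k+4$. Taylor's formula with integral remainder, for the largest such $k$, gives the expansion in $(ii)$. Its constant term vanishes and $r_1>0$, by~\eqref{eq:known}. \hfill$\Box$

\section{Open questions}

On a regular tree the survival function continues analytically past $p_c$. The discs in Theorem~\ref{th:approx} shrink with $\delta$, so our method gives no such continuation.

\begin{question}
On a nonamenable transitive graph, is $g$ analytic on $[p_c,1)$?
\end{question}

The error $\delta^{s}$ comes from long loops, and there is no evident reason for their effects to cancel. Showing that they do not would require the asymptotics, and not only the order, of the expected number of long contacts.

\begin{question}
Under {\rm (Z)}, does $g$ fail to be of class $C^k$ from the right at $p_c$ as soon as $d\le2k+4$?
\end{question}

We used $d\ge9$ in Proposition~\ref{pr:finite}, and again to make contact between two large balls unlikely. The predicted exponent makes sense in every dimension above six.

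\begin{question}
Does~\eqref{eq:main} hold for sufficiently spread-out percolation in dimensions $7$ and $8$?
\end{question}

\end{document}
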